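\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ba}{\backslash}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Dimension rigidity via recurrence]{Hausdorff measure and dimension rigidity via recurrence of convex cores}
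\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a discrete group of isometries of a proper CAT$(-1)$ space, with critical exponent $\delta$ and limit set $\La$. Assuming that the convex core is recurrent, we prove that the non-conical part of $\La$ has zero $\delta$-dimensional Hausdorff measure. It follows that $\cH^\delta(\La)$ is finite. If it is positive, then $\Ga$ is of divergence type and $\cH^\delta$ is its conformal measure.

We deduce that $\delta$ is at least the topological dimension $k$ of $\La$, with equality exactly when $\La$ bounds an isometric copy of $\bH^{k+1}$. This extends theorems of Sullivan, Bowen, Bishop, Bonk--Kleiner and Kapovich, in all dimensions, to groups with no finiteness property. The main tool is a lower bound for the Poincar\'e series in terms of the Hausdorff content of $\La$ and the capacity of the core.
\end{abstract}
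\maketitle

\section{Introduction}
Let $X$ be a proper CAT$(-1)$ space, for instance a rank one symmetric space of curvature at most $-1$. Let $\Ga<\Isom(X)$ be a non-elementary discrete group with limit set $\La$, conical limit set $\La_c$ and critical exponent $\delta<\infty$. It is of \emph{divergence type} if $\sum_{\ga\in\Ga}e^{-\delta d(o,\ga o)}=\infty$ for $o\in X$.

Kim and Oh \cite{KO}, extending work of Sullivan, Tukia and Yue, showed that conformal measures detect rigidity. For a Zariski dense group of divergence type in a rank one Lie group, a representation extends to the Lie group exactly when its boundary map respects conformal measure classes. Two questions lie behind any use of such a criterion. Which groups are of divergence type? And what is their conformal measure?

For convex cocompact groups, Sullivan \cite{Su79} answered both: the group is of divergence type, and the measure is the Hausdorff measure of $\La$. This identification also underlies Bowen's theorem \cite{Bowen} that a quasi-Fuchsian limit set of dimension one is a round circle. For general discrete groups, both the identification and the rigidity fail. We show that a single condition on the quotient, recurrence of its convex core, is enough for a theorem of each kind.

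\subsection*{Recurrent cores}
Let $C\subset X$ be the union of all geodesic lines with both endpoints in $\La$, and let $Y$ be its closed $1$-neighborhood. Fix $o\in C$. A \emph{volume} is a $\Ga$-invariant Borel measure $m$ on $Y$ such that, for some $r_0,v>0$,
\begin{equation}\label{vol}
v\le m(B(y,r_0))\le v^{-1}\quad\text{for all }y\in Y .
\end{equation}
A \emph{cutoff} is a $\Ga$-invariant function $\chi:Y\to[0,1]$ with $\chi(o)=1$ that vanishes outside a bounded neighborhood of $\Ga o$. Let $\osc_R\chi(y)$ be the oscillation of $\chi$ on $B(y,R)\cap Y$, and put
$$\cE_R(\chi)=\int_{\Ga\ba Y}(\osc_R\chi)^2\,dm,\qquad \Capa_R=\inf\{\cE_R(\chi):\chi\text{ a cutoff}\}.$$

\begin{definition}
The group $\Ga$ has \emph{recurrent core} if there is a volume for which $\Capa_R=0$ for every $R>0$.
\end{definition}

This is a coarse form of the usual notion. When $X$ is a pinched Hadamard manifold, it holds if reflected Brownian motion in the unit neighborhood of the convex core is recurrent. It also holds whenever the core has at most quadratic volume growth (section \ref{s:rec}). Examples include convex cocompact groups, their normal subgroups with quotient $\Z$ or $\Z^2$, geometrically finite Kleinian groups, and all hyperbolic manifolds with ergodic geodesic flow. We assume nothing about finite generation, torsion or injectivity radius.

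\subsection*{Hausdorff measure as a conformal measure}
We write $\cH^s$ for Hausdorff measure in the visual metric at $o$.

\begin{theorem}\label{measure}
If $\Ga$ has recurrent core, then
$$\cH^\delta(\La-\La_c)=0,\qquad \cH^\delta(\La)<\infty,\qquad \dim_H\La=\delta .$$
If moreover $\cH^\delta(\La)>0$, then $\Ga$ is of divergence type, and $\cH^\delta|_\La$ is a constant multiple of its unique conformal measure of dimension $\delta$.
\end{theorem}

The first equality is an analogue, in the dimension $\delta$, of Ahlfors' measure conjecture. It cannot be improved to a drop in dimension: for a finitely generated Kleinian group with a degenerate end, $\La-\La_c$ has dimension two (see \cite{MY}). When $\cH^\delta(\La)>0$, the theorem supplies the divergence hypothesis of \cite[Theorem 1.2]{KO} and identifies the measure appearing there.

\subsection*{Dimension rigidity}
\begin{theorem}\label{rigid}
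Suppose that $\Ga$ has recurrent core, and let $k$ be the topological dimension of $\La$. Then
$$\delta\ge k,$$
and equality holds if and only if $C$ is isometric to the real hyperbolic space $\bH^{k+1}$.

Moreover, if $\delta$ is an integer, then either $C$ is isometric to $\bH^{\delta+1}$ or $\La$ is purely $\delta$-unrectifiable.
\end{theorem}

For $X=\bH^n$, equality thus means that $\La$ is a round sphere. The limit set is not assumed to be a manifold, or to be locally connected. A compact metric space that is not totally disconnected has topological dimension at least one, so we obtain Bowen's dichotomy:

\begin{cor}
Let $\Ga<\Isom(\bH^n)$ have recurrent core. Then $\La$ is totally disconnected, or $\La$ is a round circle, or $\delta>1$.
\end{cor}

\subsection*{Representations}
Recurrence is preserved by equivariant quasi-isometries. For deformations of manifolds with ergodic geodesic flow, a hypothesis on measure classes can therefore be replaced by the equality of two numbers.

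\begin{cor}\label{rep}
Let $n\ge2$, and let $\Ga_0<\Isom(\bH^n)$ be a discrete group whose Poincar\'e series diverges at $n-1$. Let $\rho:\Ga_0\to\Isom(X)$ be a faithful representation admitting an equivariant quasi-isometric embedding $\bH^n\to X$. Then $\delta_{\rho(\Ga_0)}\ge n-1$, with equality if and only if the limit set of $\rho(\Ga_0)$ bounds an isometric copy of $\bH^n$. If equality holds and $n\ge3$, there is a $\rho$-equivariant isometric embedding $\bH^n\to X$.
\end{cor}

\subsection*{On earlier results}
For geometrically finite Kleinian groups, Theorem \ref{measure} is due to Sullivan \cite{Su79,Su84}. For finitely generated Kleinian groups in dimension three, it follows from tameness together with \cite{Ca,BJ}. The argument of Thurston and Canary there relies on the Laplacian and on $\delta=2$. Beyond these classes, Falk and Matsuzaki \cite{FM} studied when $\delta=\dim_H\La$ in terms of the growth of the core. Liu and Wang \cite{LW} recently proved this equality for finitely generated groups with $\delta<1$.

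After Bowen, dimension rigidity was proved for representations of cocompact lattices by Bourdon \cite{Bo96} and Yue \cite{Yue}. Bonk and Kleiner \cite{BK} proved it for convex cocompact groups of CAT$(-1)$ spaces. Kapovich \cite{Ka} proved it for geometrically finite Kleinian groups; see also \cite{DSU2}. Bishop and Jones \cite{BJ} treated finitely generated Kleinian groups in dimension three. The closest result without a finiteness assumption is Bishop's theorem \cite{Bi}, which is the case $n=2$, $X=\bH^3$ of Corollary \ref{rep}. Its proof uses plane conformal geometry.

\begin{remark}
Recurrence cannot be dropped. If $\Ga$ is a normal subgroup of a convex cocompact Kleinian group with quotient $\Z^3$, its core has cubic growth. Then $\cH^\delta(\La)>0$ while $\cH^\delta(\La_c)=0$, by \cite{Re}. Patterson \cite{Pa} constructed groups with $\La=\bS^{n-1}$ and $\delta<n-1$. Finally, every Fuchsian group of the first kind with a transient quotient has a quasiconformal deformation whose limit set is rectifiable but not round \cite{AZ}.
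\end{remark}

\subsection*{Poincar\'e series, capacity and the proofs}
The main estimate holds whether or not the core is recurrent. Let $\cH^s_\infty$ denote Hausdorff content.

\begin{theorem}\label{ineq}
Let $m$ be a volume and $s>0$. There are $R,c>0$, depending only on $s$, $r_0$ and $v$, such that
$$\sum_{\ga\in\Ga}e^{-s\,d(o,\ga o)}\ \ge\ c\,\frac{\cH^s_\infty(\La)^2}{\Capa_R}$$
whenever $\cH^s_\infty(\La)>0$. The series diverges if $\Capa_R=0$.
\end{theorem}

To prove it, we choose geodesic rays from $o$ according to a Frostman measure on $\La$, and stop them near a level set of a cutoff. Two rays stopped at the same place in $\Ga\ba X$ form a loop, and the Cauchy--Schwarz inequality shows that there are many such pairs. Doubling paths in this way goes back to Kesten \cite{Ke}, and summing over level sets to the recurrence test of Nash-Williams \cite{NW}.

The difficulty is that one loop can arise from unboundedly many pairs and levels. At the critical exponent no such loss can be afforded. We remove it by discarding the stopping points at which a certain potential is large. A single surviving pair then controls all pairs that form the same loop at all deeper levels.

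Theorem \ref{rigid} follows from Theorem \ref{measure} by finding a rectifiable piece of $\La$ and magnifying it at a conical point. This last step follows ideas of \cite{BK,DSU2}.

\subsection*{Organization}
Section \ref{s:pre} collects background, and section \ref{s:rec} gives criteria for recurrence. Section \ref{s:main} proves the main estimate and Theorem \ref{ineq}. Theorem \ref{measure} is proved in section \ref{s:meas}. Section \ref{s:blow} contains the magnification argument, and section \ref{s:proofs} the proofs of Theorem \ref{rigid} and Corollary \ref{rep}.

\section{Preliminaries}\label{s:pre}
Balls are open, and $|x|=d(o,x)$. The Gromov product
$$(x|y)=\tfrac12\big(|x|+|y|-d(x,y)\big)$$
extends continuously to $X\cup\partial X$. The visual metric $d_o(\xi,\zeta)=e^{-(\xi|\zeta)}$ is a metric on $\partial X$ of diameter at most one \cite{Bo95}. Let $\xi_t$ be the point of the ray $[o,\xi)$ at distance $t$ from $o$.

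\subsection*{Geometry of rays}
Geodesic triangles, possibly with ideal vertices, are $1$-thin. In particular $[o,\xi)\subset Y$ for all $\xi\in\La$. For an absolute constant $c_0$ we have
\begin{align}
(x|z)&\ge\min\{(x|y),(y|z)\}-c_0,\label{hyp}\\
(\xi_t|\zeta_\tau)&\le\min\{t,\tau,(\xi|\zeta)\},\label{mono}\\
d(\xi_t,\zeta_t)&\le e^t\,d_o(\xi,\zeta).\label{conv}
\end{align}
For \eqref{conv}, note that $\sinh(d(\xi_t,\zeta_t)/2)/\sinh t$ is the sine of half the comparison angle at $o$. It therefore increases with $t$, and its limit is $d_o(\xi,\zeta)$.

The shadow $O_a(x)$ is the set of $\xi\in\partial X$ such that $[o,\xi)$ meets $B(x,a)$. By \eqref{mono},
\begin{equation}\label{shad}
\diam O_a(x)\le e^{2a-|x|}.
\end{equation}
A point $\xi\in\La$ is \emph{conical} if, for some $a$, it lies in $O_a(\ga o)$ for infinitely many $\ga$. Thus $\xi$ is non-conical exactly when $d(\xi_t,\Ga o)\to\infty$.

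For $\ga\in\Ga$ and $\eta,\eta'\in\partial X$,
\begin{equation}\label{der}
d_o(\ga\eta,\ga\eta')=e^{-|\ga o|}\,e^{(\eta|\ga^{-1}o)+(\eta'|\ga^{-1}o)}\,d_o(\eta,\eta').
\end{equation}

\subsection*{Conformal measures}
A probability measure $\mu$ on $\La$ is \emph{conformal of dimension $s$} if
\begin{equation}\label{conf}
\frac{d\ga_*\mu}{d\mu}(\xi)=e^{s(2(\xi|\ga o)-|\ga o|)}\quad\text{for all }\ga\in\Ga.
\end{equation}
By \eqref{der}, $\cH^s|_\La$ obeys the same transformation rule. We have $\delta>0$, since $\Ga$ is non-elementary.

\begin{theorem}[\cite{Su79}, {\cite[Chapter 1]{Ro}}; \cite{BJ,DSU1} for (3)]\label{PS}\
\begin{enumerate}
\item There is a conformal measure $\mu$ of dimension $\delta$ with support $\La$. There are $a_0,c_1>0$ such that $\mu(O_{a_0}(\ga o))\ge c_1e^{-\delta|\ga o|}$ for all $\ga\in\Ga$.
\item If $\Ga$ is of divergence type, then $\mu$ is unique and ergodic.
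\item $\dim_H\La_c=\delta$.
\end{enumerate}
\end{theorem}

\subsection*{Frostman measures}
Call a Borel measure $\nu$ on $\La$ \emph{$s$-Frostman} if $\nu(F)\le(\diam F)^s$ for every Borel set $F$. In particular $\nu(\La)\le1$.

\begin{theorem}[\cite{Ho}, {\cite[8.16 and 8.17]{Ma}}]\label{frost}
Every Borel set $E\subset\La$ with $\cH^s(E)>0$ carries a non-zero $s$-Frostman measure. There is an $s$-Frostman measure with $\nu(\La)\ge30^{-s}\cH^s_\infty(\La)$.
\end{theorem}

\subsection*{Integration on the quotient}
Choose a Borel function $w\ge0$ on $Y$ with $\sum_\ga w(\ga y)=1$ for all $y$. For a $\Ga$-invariant Borel function $F\ge0$, we set $\int_{\Ga\ba Y}F\,dm=\int_YFw\,dm$. This does not depend on $w$, and for Borel $\varphi\ge0$,
\begin{equation}\label{unfold}
\int_{\Ga\ba Y}F(y)\sum_{\ga\in\Ga}\varphi(\ga y)\,dm(y)=\int_YF\varphi\,dm .
\end{equation}
The function $\osc_R\chi$ is lower semicontinuous for any $\chi$, so cutoffs need not be measurable.

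\section{Criteria for recurrence}\label{s:rec}
\begin{lemma}
Let $m$ be a volume, and put $\ell(y)=d(y,\Ga o)$. If the set $\{\ell\le T\}\subset\Ga\ba Y$ has measure $O(T^2)$, then $\Ga$ has recurrent core.
\end{lemma}
\begin{proof}
Take $\chi=(1-\log(1+\ell)/\log T)_+$. Then $\osc_R\chi=O_R\big(1/((1+\ell)\log T)\big)$, and $\osc_R\chi$ vanishes where $\ell>T+R$. Summing over dyadic ranges of $\ell$ gives $\cE_R(\chi)=O_R(1/\log T)$.
\end{proof}

For a convex cocompact group and its normal subgroups with quotient $\Z$ or $\Z^2$, one can take for $m$ the counting measure on an orbit of the convex cocompact group.

Suppose now that $X$ is a Hadamard manifold with curvature in $[-b^2,-1]$. Let $N$ be the closed $1$-neighborhood of the convex hull of $\La$. Recurrence of reflected Brownian motion on $\Ga\ba N$ is equivalent to the following condition. There are invariant Lipschitz functions $\varphi:N\to[0,1]$, compactly supported modulo $\Ga$ and equal to $1$ on $B(o,1)$, with $\int_{\Ga\ba N}|\nabla\varphi|^2$ arbitrarily small.

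\begin{lemma}\label{brown}
Under this condition, $\Ga$ has recurrent core with respect to the Riemannian volume, for any choice of $o\in C$.
\end{lemma}
\begin{proof}
Volume comparison gives \eqref{vol} with $r_0=2$. Let $p$ be the nearest point projection to the convex hull. Given $\varphi$, let $\chi(y)$ be the average of $\varphi$ over $B(p(y),1)$. This is a cutoff.

For $y'\in B(y,R)\cap Y$, the ball $B(p(y'),1)$ lies in the convex set $N_y=N\cap B(y,R+2)$. The Poincar\'e inequality holds on $N_y$ with a constant depending only on $R$, $b$ and $\dim X$; this follows from the segment inequality \cite[Theorem 2.11]{CC}. Hence $(\osc_R\chi(y))^2\le\mathrm{const}\int_{N_y}|\nabla\varphi|^2$. Integrating over $\Ga\ba Y$ gives $\cE_R(\chi)\le\mathrm{const}\int_{\Ga\ba N}|\nabla\varphi|^2$.
\end{proof}

\section{Poincar\'e series and capacity}\label{s:main}
In this section we fix $s>0$, a volume $m$ and an $s$-Frostman measure $\nu$. Put $\kappa=s/2$ and $D=2r_0$. Constants implied by $\lesssim$ depend only on $s$, $r_0$ and $v$.

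Let $\lambda$ be the image of $d\nu(\xi)\,dt$ under the map $\La\times[0,\infty)\to Y$, $(\xi,t)\mapsto\xi_t$. A ray spends time at most $2a$ in a ball of radius $a$. So \eqref{shad} gives
\begin{equation}\label{lam}
\lambda(B(x,a))\le2a\,e^{2sa}\,e^{-s|x|}\quad\text{for all }x\in X.
\end{equation}
For a $\kappa$-Lipschitz function $V:X\to[0,\kappa]$, define
$$A_V(z)=\int_{[o,z]}V,\qquad U_V(z)=e^{s|z|}\int e^{-s\,d(z,x)}\,V(x)\,d\lambda(x).$$
We think of $V$ as the rate at which rays are stopped. Then $e^{-A_V(z)}$ is the chance of reaching $z$, and $Ve^{-A_V}\lambda$ is the distribution of the stopping point.

\subsection*{Good stopping points}
Put $K=4(1+2^{s+2}e^{\kappa})$, and let
$$G_V=\{z: U_V(z)\le K,\ A_V(z)\le\log4\},\qquad \omega_V=\mathbf 1_{G_V}\,Ve^{-A_V}\lambda .$$

\begin{lemma}\label{good}
If $\int_0^\infty V(\xi_t)\,dt=\infty$ for $\nu$-almost every $\xi$, then $\omega_V(Y)\ge\nu(\La)/2$.
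\end{lemma}
\begin{proof}
Write $A=A_V$, $U=U_V$ and $\omega^0=Ve^{-A}\lambda$. Since $\frac{d}{dt}A(\xi_t)=V(\xi_t)$, the measure $\omega^0$ has mass $\nu(\La)$, and it gives mass $\frac34\nu(\La)$ to $\{A\le\log4\}$. By Markov's inequality, it suffices to prove
\begin{equation}\label{meanU}
\int U\,d\omega^0\le\tfrac K4\,\nu(\La).
\end{equation}
For $z=\zeta_\tau$ and $x=\xi_t$, inequality \eqref{mono} gives
$$e^{s|z|-s\,d(z,x)}=e^{-st+2s(x|z)}\le e^{-st}\Big(1+2s\int_0^{\min\{t,\tau,(\xi|\zeta)\}}e^{2su}\,du\Big).$$
The term $1$ contributes at most $(\kappa/s)\nu(\La)^2\le\nu(\La)$ to \eqref{meanU}. In the other term we first integrate over $\tau\ge u$, using $\int_u^\infty V(\zeta_\tau)e^{-A(\zeta_\tau)}d\tau\le e^{-A(\zeta_u)}$. Its contribution is thus at most
$$2s\int d\nu(\xi)\int_0^\infty V(\xi_t)e^{-st}\,dt\int_0^te^{2su}\,du\int_{\{\zeta:(\xi|\zeta)\ge u\}}e^{-A(\zeta_u)}\,d\nu(\zeta).$$
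Let $(\xi|\zeta)\ge u$ and $u\le t$. By \eqref{conv} and the Lipschitz property, $|A(\zeta_u)-A(\xi_u)|\le\kappa$. Since $V\le\kappa$, it follows that
$$e^{-A(\zeta_u)}\le e^\kappa\,e^{\kappa(t-u)}\,e^{-A(\xi_t)}.$$
The set of such $\zeta$ has $\nu$-measure at most $2^se^{-su}$. So the contribution is at most
$$2s\,2^se^\kappa\int d\nu(\xi)\int_0^\infty V(\xi_t)e^{-A(\xi_t)}\,dt\int_0^te^{-(s-\kappa)(t-u)}\,du\ \le\ 2^{s+2}e^\kappa\nu(\La).$$
This proves \eqref{meanU}.
\end{proof}

\subsection*{One good pair controls all pairs}
\begin{lemma}\label{pair}
Let $\ga\in\Ga$. Suppose that there are $z,z'\in G_V$ with $d(z,\ga z')<D$. Then
$$\iint_{\{d(x,\ga x')<D\}}V(x)V(x')\,d\lambda(x)\,d\lambda(x')\ \lesssim\ e^{-s|\ga o|}.$$
\end{lemma}
\begin{proof}
Put $T=|\ga o|$, $j(x)=(x|\ga o)$ and $j'(x')=(x'|\ga^{-1}o)$. We have
$$j(x)+j'(x')-T=\tfrac12\big(d(o,x)-d(o,\ga x')\big)+\tfrac12\big(d(\ga o,\ga x')-d(\ga o,x)\big).$$
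Hence $|j(x)+j'(x')-T|\le D$ whenever $d(x,\ga x')<D$. This applies in particular to $(z,z')$. So every pair in the domain of integration satisfies
$$j(x)\le j(z)+2D\qquad\text{or}\qquad j'(x')\le j'(z')+2D .$$
Replacing $\ga$ by $\ga^{-1}$ and exchanging the two variables interchanges these conditions. It is therefore enough to treat the first.

If $j(x)\le j(z)+2D$, then \eqref{hyp} gives $(x|z)\ge j(x)-2D-c_0$. Therefore
$$d(x,\ga o)=|x|+T-2j(x)\ge T+d(x,z)-|z|-4D-2c_0 .$$
For such $x$, the integral over $x'$ is, by \eqref{lam}, at most
$$\kappa\,\lambda(B(\ga^{-1}x,D))\lesssim e^{-s\,d(x,\ga o)}\lesssim e^{-sT}e^{s|z|}e^{-s\,d(x,z)}.$$
Integrating against $V(x)\,d\lambda(x)$ gives a bound $\lesssim e^{-sT}U_V(z)\le Ke^{-sT}$.
\end{proof}

\subsection*{Main proposition}
For $E\subset\La$, let $\Ga_E$ be the set of $\ga\in\Ga$ such that $d(\xi_t,\ga\xi'_{t'})<D$ for some $\xi,\xi'\in E$ and $t,t'\ge0$. A $\Ga$-invariant function $\chi:Y\to[0,1]$ \emph{separates $E$ from $o$} if $\chi(o)=1$ and, for each $\xi\in E$, we have $\chi(\xi_t)=0$ for all large $t$. Every cutoff separates $\La-\La_c$ from $o$. Put
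$$L=1+\kappa^{-1}\log4,\qquad R=r_0+L+1 .$$

\begin{prop}\label{key}
Let $\nu$ be carried by a Borel set $E$, and let $\chi$ separate $E$ from $o$. If the series below converges, then
$$\nu(\La)^2\ \lesssim\ \cE_R(\chi)\sum_{\ga\in\Ga_E}e^{-s|\ga o|}.$$
\end{prop}
\begin{proof}
We may assume that $\nu\ne0$ and $\cE_R(\chi)<\infty$. For $0<r<1$, put
$$W_r=\{y\in Y:\chi(y)\le r\},\qquad V_r(x)=\kappa\,\big(1-d(x,W_r)\big)_+ .$$
The function $V_r(x)$ is $\kappa$-Lipschitz in $x$ and non-decreasing in $r$, hence jointly measurable. For $\xi\in E$ we have $V_r(\xi_t)=\kappa$ for large $t$, so Lemma \ref{good} applies. Write $G_r=G_{V_r}$ and $\omega_r=\omega_{V_r}$, and define a $\Ga$-invariant function on $Y$ by
$$J_r(y)=\sum_{\ga\in\Ga}\omega_r\big(B(\ga y,r_0)\big).$$
By \eqref{unfold}, \eqref{vol} and Lemma \ref{good},
\begin{equation}\label{first}
\int_{\Ga\ba Y}J_r\,dm=\int m(B(x,r_0))\,d\omega_r(x)\ge\tfrac v2\,\nu(\La).
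\end{equation}

\medskip
\noindent{\bf Step 1: stopping points lie near the level $r$.}
Let $I(y)$ be the closed interval between the infimum and the supremum of $\chi$ on $B(y,R)\cap Y$. Its length is $g(y):=\osc_R\chi(y)$. We claim that $J_r(y)>0$ implies $r\in I(y)$.

By invariance, we may assume that $B(y,r_0)$ contains a point $z=\xi_t\in G_r$ with $\xi\in E$ and $V_r(z)>0$. There is then a point of $W_r$ within distance $1$ of $z$. There is also a point of $[o,z]$ within distance $L$ of $z$ at which $\chi>r$. Indeed, if $t\le L$ we may take $o$. If $t>L$ and there were no such point, then $A_{V_r}(z)\ge\kappa L>\log4$, contrary to $z\in G_r$. Both points lie in $B(y,R)$, which proves the claim.

\medskip
\noindent{\bf Step 2: the second moment.}
Put $h(y,r)=1/g(y)$ if $g(y)>0$ and $r\in I(y)$, and $h(y,r)=0$ otherwise. Then
\begin{equation}\label{h}
\int_0^1h(y,r)\,dr\le1 .
\end{equation}
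If $g(y)=0$, then $J_r(y)>0$ for at most one $r$. We integrate \eqref{first} over $r$ and apply the Cauchy--Schwarz inequality on the set $\{h>0\}$. The integral of $g$ over that set is at most $\int g^2\,dm=\cE_R(\chi)$. Thus
$$\nu(\La)^2\lesssim\cE_R(\chi)\int_0^1\int_{\Ga\ba Y}J_r(y)^2\,h(y,r)\,dm(y)\,dr .$$
By \eqref{unfold}, the double integral equals $\sum_\ga Q_\ga$, where
$$Q_\ga=\int_0^1\int_Y\omega_r\big(B(y,r_0)\big)\,\omega_r\big(B(\ga^{-1}y,r_0)\big)\,h(y,r)\,dm(y)\,dr .$$
Clearly $Q_\ga=0$ unless $\ga\in\Ga_E$. It remains to show that $Q_\ga\lesssim e^{-s|\ga o|}$.

\medskip
\noindent{\bf Step 3: the contribution of one loop.}
Let $S$ be the set of $r$ for which there are $z,z'\in G_r$ with $d(z,\ga z')<D$. The integrand of $Q_\ga$ vanishes for $r\notin S$. Fix $r_1\in S$. For every $r\le r_1$ we have
$$\omega_r\le V_r\lambda\le V_{r_1}\lambda .$$
By \eqref{h}, the part of $Q_\ga$ coming from $r\le r_1$ is therefore at most
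\begin{multline*}
\int_Y(V_{r_1}\lambda)\big(B(y,r_0)\big)\,(V_{r_1}\lambda)\big(B(\ga^{-1}y,r_0)\big)\,dm(y)\\
\le v^{-1}\iint_{\{d(x,\ga x')<D\}}V_{r_1}(x)V_{r_1}(x')\,d\lambda(x)\,d\lambda(x').
\end{multline*}
Since $r_1\in S$, Lemma \ref{pair} shows that this is $\lesssim e^{-s|\ga o|}$, uniformly in $r_1$. Letting $r_1$ tend to $\sup S$ finishes the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{ineq}}
We may assume that the series converges. By Theorem \ref{frost}, choose an $s$-Frostman measure with $\nu(\La)\ge30^{-s}\cH^s_\infty(\La)$. By \eqref{shad}, $\sum_\ga\nu(O_a(\ga o))<\infty$ for every $a$. So $\nu(\La_c)=0$, by the Borel--Cantelli lemma. Now apply Proposition \ref{key} to $E=\La-\La_c$ and take the infimum over all cutoffs. \qed

\section{Hausdorff measure of limit sets}\label{s:meas}
Let $\mu$ and $a_0$ be as in Theorem \ref{PS}. For a segment or ray $\sigma$, put
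$$n_a(\sigma)=\#\{\ga\in\Ga:d(\ga o,\sigma)<a\}.$$

\subsection*{Non-conical points}
The loops formed from non-conical rays rarely return to the base point. The shadow lemma shows that there are few such loops.

\begin{lemma}\label{few}
For $q\ge1$, let $\Ga_q=\{\ga\in\Ga:n_{2a_0}([o,\ga o])\le q\}$. Then $\sum_{\ga\in\Ga_q}e^{-\delta|\ga o|}\le q/c_1$.
\end{lemma}
\begin{proof}
Suppose that $\xi\in O_{a_0}(\ga_io)$ for distinct $\ga_1,\dots,\ga_p\in\Ga_q$. Choose $t_i$ with $d(\xi_{t_i},\ga_io)<a_0$, and order them so that $t_p$ is the largest. By convexity, every point of $[o,\xi_{t_p}]$ is within $a_0$ of $[o,\ga_po]$. Hence $d(\ga_io,[o,\ga_po])<2a_0$ for all $i$, and so $p\le q$. Thus $\sum_{\ga\in\Ga_q}\mu(O_{a_0}(\ga o))\le q$, and Theorem \ref{PS}(1) applies.
\end{proof}

The next statement does not require the whole core to be recurrent. It applies, for example, to the rays that escape through a single recurrent end.

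\begin{prop}\label{null}
Let $m$ be a volume, and let $E_0\subset\La-\La_c$ be a Borel set. Suppose that for every $R$ there are functions $\chi$ separating $E_0$ from $o$ with $\cE_R(\chi)$ arbitrarily small. Then $\cH^\delta(E_0)=0$.
\end{prop}
\begin{proof}
Suppose not, and put $a=2a_0+D+1$. For non-conical $\xi$, the number $n_a([o,\xi))$ is finite. So for some $q$, the Borel set
$$E=\{\xi\in E_0:n_a([o,\xi))\le q\}$$
has $\cH^\delta(E)>0$. It carries a non-zero $\delta$-Frostman measure $\nu$.

Let $\ga\in\Ga_E$, say $d(\xi_t,\ga\xi'_{t'})<D$ with $\xi,\xi'\in E$. The segment $[o,\ga o]$ lies in the $1$-neighborhood of $[o,\xi_t]\cup[\xi_t,\ga o]$. By convexity, $[\xi_t,\ga o]$ lies in the $D$-neighborhood of $\ga[o,\xi')$. It follows that
$$n_{2a_0}([o,\ga o])\le n_a([o,\xi))+n_a([o,\xi'))\le2q .$$
Thus $\Ga_E\subset\Ga_{2q}$. Proposition \ref{key} with $s=\delta$ and Lemma \ref{few} give $\nu(\La)^2\lesssim(2q/c_1)\,\cE_R(\chi)$. Since $\cE_R(\chi)$ can be arbitrarily small, $\nu=0$, a contradiction.
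\end{proof}

\subsection*{Proof of Theorem \ref{measure}}
Proposition \ref{null} gives $\cH^\delta(\La-\La_c)=0$. The rest of the argument is standard.

For $a\ge a_0$, let $\La_a$ be the set of points lying in $O_a(\ga o)$ for infinitely many $\ga$. By \eqref{shad} and Theorem \ref{PS}(1), each $\xi\in\La_a$ is the center of arbitrarily small closed balls, of radius $r$ say, whose $\mu$-measure is at least $c_1e^{-2a\delta}r^\delta$. The $5r$-covering lemma then gives a constant $c_a$ with $\cH^\delta(F)\le c_a\,\mu(F)$ for all Borel sets $F\subset\La_a$. As $\La_c$ is the increasing union of the sets $\La_a$, the measure $\cH^\delta|_\La$ is $\sigma$-finite and absolutely continuous with respect to $\mu$.

Suppose that $\cH^\delta(\La)>0$. Then $\cH^\delta(\La_a)>0$ for some $a$. Covering $\La_a$ by shadows and using \eqref{shad}, we see that $\sum_\ga e^{-\delta|\ga o|}=\infty$. So $\mu$ is unique and ergodic. Both $\cH^\delta|_\La$ and $\mu$ satisfy \eqref{conf}, so the density $d\cH^\delta/d\mu$ is $\Ga$-invariant. It is finite almost everywhere, and is therefore a finite positive constant.

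In all cases $\cH^\delta(\La)<\infty$, so $\dim_H\La\le\delta$. The reverse inequality is Theorem \ref{PS}(3). \qed

\section{Magnification at a conical point}\label{s:blow}
A metric space is \emph{purely $k$-unrectifiable} if every Lipschitz image in it of a subset of $\R^k$ has zero $\cH^k$-measure.

\begin{prop}\label{blow}
Let $k\ge1$ be an integer. Suppose that $\cH^k(\La)<\infty$, that $\cH^k(\La-\La_c)=0$, and that $\cH^k|_\La$ has support $\La$. If $\La$ is not purely $k$-unrectifiable, then $C$ is isometric to $\bH^{k+1}$.
\end{prop}
\begin{proof}
We use two results of Kirchheim \cite[Lemma 4 and Theorem 2]{Ki}. First, there is a bi-Lipschitz embedding $\phi:P\to\La$ of a compact set $P\subset\R^k$ of positive measure. Second, at almost every $p\in P$ there is a norm $\|\cdot\|$ on $\R^k$ such that
\begin{equation}\label{md}
d_o(\phi(u),\phi(u'))=\|u-u'\|+o(|u-p|+|u'-p|)\quad\text{for }u,u'\in P.
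\end{equation}
By the density theorem \cite[2.10.19(4)]{Fe}, for almost every $p\in P$ the point $\xi=\phi(p)$ satisfies
\begin{equation}\label{dens}
\cH^k\big(B(\xi,r)\cap\La-\phi(P)\big)=o(r^k).
\end{equation}
Choose a Lebesgue density point $p$ of $P$ such that \eqref{md} and \eqref{dens} hold and $\xi$ is conical. We may assume that $p=0$.

Choose $\ga_j\to\infty$ in $\Ga$ with $\ga_jo$ at bounded distance from $[o,\xi)$, and put $r_j=e^{-|\ga_jo|}$. After passing to a subsequence, $\ga_j^{-1}o\to\zeta\in\La$ and $\ga_j^{-1}\xi\to\xi^*\in\La$. The products $(\ga_j^{-1}\xi|\ga_j^{-1}o)$ are bounded, so $\xi^*\ne\zeta$. On $Z=\La-\{\zeta\}$, put
$$d_\zeta(\eta,\eta')=\frac{d_o(\eta,\eta')}{d_o(\eta,\zeta)\,d_o(\eta',\zeta)}.$$
Formula \eqref{der} and the continuity of the Gromov product show the following.
\begin{enumerate}
\item[(a)] Uniformly on compact subsets of $Z$, we have $d_o(\ga_j\eta,\ga_j\eta')=(1+o(1))\,r_j\,d_\zeta(\eta,\eta')$. In particular $d_\zeta$ is a metric.
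\item[(b)] If $\eta_j\to\zeta$, then $d_o(\ga_j\eta_j,\xi)/r_j\to\infty$.
\end{enumerate}

Define $\iota_j(u)=\ga_j^{-1}\phi(r_ju)$ for $u\in r_j^{-1}P$. Since $0$ is a density point, every point of $\R^k$ is a limit of points $u_j\in r_j^{-1}P$. By (b), the maps $\iota_j$ send any bounded set into a fixed compact subset of $Z$ for large $j$. By (a) and \eqref{md},
$$d_\zeta(\iota_j(u),\iota_j(u'))=\|u-u'\|+o(1)$$
uniformly on bounded sets. After passing to a subsequence, we obtain an isometric embedding $\iota:(\R^k,\|\cdot\|)\to(Z,d_\zeta)$ such that $\iota_j(u_j)\to\iota(u)$ whenever $u_j\to u$. Its image is complete, hence closed.

We claim that $\iota$ is onto. Otherwise there is a non-empty open set $O\subset Z$ whose closure is compact in $Z$ and disjoint from $\iota(\R^k)$. By (a), $\ga_jO\subset B(\xi,Mr_j)$ for some $M$ and all large $j$. If $\phi(r_ju_j)\in\ga_jO$ for infinitely many $j$, then these $u_j$ are bounded, because $\phi$ is bi-Lipschitz. The points $\iota_j(u_j)\in O$ would then accumulate on $\iota(\R^k)$, which is impossible. So $\ga_jO$ is disjoint from $\phi(P)$ for large $j$. But \eqref{der} gives $\cH^k(\ga_jO)\ge r_j^k\,\cH^k(O)$, and $\cH^k(O)>0$. This contradicts \eqref{dens}.

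The visual metric of a CAT$(-1)$ space satisfies Ptolemy's inequality \cite{FS}, and hence so does $d_\zeta$. A norm satisfying Ptolemy's inequality is Euclidean \cite{Sc}. Therefore $\iota$, extended by $\iota(\infty)=\zeta$, is a cross-ratio preserving homeomorphism $\partial\bH^{k+1}\to\La$. By Bourdon's theorem \cite[Th\'eor\`eme 0.1]{Bo96}, any cross-ratio preserving embedding $\partial\bH^{k+1}\to\partial X$ extends to an isometric embedding $\bH^{k+1}\to X$. Its image is the union of the lines joining points of $\La$, which is $C$.
\end{proof}

\section{Proofs of the rigidity theorems}\label{s:proofs}
We need one further result from geometric measure theory.

\begin{theorem}\label{rect}
A compact metric space of topological dimension $k\ge1$ and finite $\cH^k$-measure is not purely $k$-unrectifiable.
\end{theorem}

This is classical for $k=1$. For subsets of Euclidean space it is due to Federer \cite{Fe47}, and this case suffices when $X=\bH^n$. The general statement is Theorem 1.3 of the preprint of Bate and Weigt \cite{BW}, which removes a density hypothesis from a theorem of David and Le Donne \cite{DL}.

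\subsection*{Proof of Theorem \ref{rigid}}
Suppose first that $\delta$ is an integer and that $\La$ is not purely $\delta$-unrectifiable. Then $\cH^\delta(\La)>0$. By Theorem \ref{measure}, $\cH^\delta|_\La$ is a finite positive multiple of $\mu$ and is carried by $\La_c$. Proposition \ref{blow} shows that $C$ is isometric to $\bH^{\delta+1}$. This proves the last assertion.

Topological dimension is at most Hausdorff dimension \cite[Chapter VII]{HW}, so $k\le\dim_H\La=\delta$. If $k=\delta$, then $k\ge1$ and $\cH^k(\La)<\infty$. By Theorem \ref{rect}, the previous paragraph applies. Conversely, if $C$ is isometric to $\bH^{k+1}$, then $(\La,d_o)$ is a round $k$-sphere, and $\delta=\dim_H\La=k$. \qed

\subsection*{Proof of Corollary \ref{rep}}
The hypothesis on $\Ga_0$ says that $\Ga_0\ba\bH^n$ has no Green function, that is, Brownian motion on it is recurrent. Its limit set is then $\bS^{n-1}$, and $\Ga_0$ has recurrent core by Lemma \ref{brown}.

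Let $\Phi:\bH^n\to X$ be the equivariant quasi-isometric embedding, and let $f$ be its boundary map. The group $\Ga=\rho(\Ga_0)$ is discrete, has finite critical exponent, and has limit set $\La=f(\bS^{n-1})$. By the Morse lemma, $\Phi(\bH^n)$ and $Y$ are at Hausdorff distance less than some $b$.

We check that $\Ga$ has recurrent core. Almost every point of $\bH^n$ has trivial stabilizer. So there is an equivariant Borel map $\Psi:\bH^n\to Y$, defined almost everywhere, at bounded distance from $\Phi$. The measure $m=\Psi_*\vol$ satisfies \eqref{vol} for large $r_0$. Choose $p_0\in\bH^n$ with $d(\Phi(p_0),o)<b$. If $\chi_0$ is a cutoff for $\Ga_0$ based at $p_0$, then
$$\chi(y)=\sup\{\chi_0(p):d(\Phi(p),y)<b\}$$
is a cutoff for $\Ga$. For each $R$ there is an $R'$, independent of $\chi_0$, such that $\osc_R\chi(\Psi(p))\le\osc_{R'}\chi_0(p)$. Hence $\cE_R(\chi)\le\cE_{R'}(\chi_0)$, and $\Capa_R=0$.

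Theorem \ref{rigid} with $k=n-1$ now gives the inequality and its equality case. Suppose that equality holds and $n\ge3$. Identifying $C$ with $\bH^n$, we see that $f$ is a quasiconformal homeomorphism of $\bS^{n-1}$ conjugating $\Ga_0$ into the M\"obius group. By Sullivan's rigidity theorem (\cite[Theorem V]{Su81}; see also \cite[Corollary 1.3]{KO}), $f$ is M\"obius. Its extension $\bH^n\to C$ is the required equivariant isometry. \qed

\end{document}
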